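\documentclass{amsart}
\usepackage[utf8]{inputenc}
\usepackage{amsmath,amssymb,amsthm}

\newtheorem{theorem}{Theorem}
\newtheorem{lemma}{Lemma}
\newtheorem{proposition}{Proposition}
\numberwithin{equation}{section}

\newcommand{\R}{\mathbb{R}}
\newcommand{\eps}{\varepsilon}
\newcommand{\FF}{\mathcal{F}}
\newcommand{\VV}{\mathcal{V}}
\DeclareMathOperator{\Lip}{Lip}
\DeclareMathOperator{\lip}{lip}
\DeclareMathOperator{\supp}{supp}
\DeclareMathOperator{\diam}{diam}

\title{Schur property is not a Lipschitz invariant}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}

\begin{abstract}
We consider Banach spaces $X$ with an unconditional basis which satisfies a nontrivial upper estimate, such as $c_0$, $\ell^p$ and $L^p$, $1<p<\infty$. We prove that for any such $X$ there is a separable space $Z$ with the Schur property which is Lipschitz isomorphic to $X\oplus Z$. It follows that neither the Schur property nor the Dunford--Pettis property is preserved by Lipschitz isomorphisms, and that one Schur space contains bi-Lipschitz copies of all separable metric spaces.
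\end{abstract}

\maketitle

\section{Introduction}

\subsection{Background and motivation}

A Banach space has the Schur property if each of its weakly null sequences tends to $0$ in norm. The purpose of this paper is to decide whether this property is determined by the Lipschitz structure of the space. We show that it is not.

Let us recall what is known. Kalton \cite{Kal04} showed that a Schur space can be uniformly homeomorphic to a space which contains $c_0$. His maps are not Lipschitz at small distances. In the opposite direction, Godefroy and Kalton \cite{GK} proved that a separable Banach space which embeds isometrically into another one also embeds into it linearly. The same is true for bi-Lipschitz embeddings if the target has the Radon--Nikod\'ym property (see \cite[Chapter 7]{BL}). The general Lipschitz case lies between these results. It is tied to the classical question whether a space which contains a bi-Lipschitz copy of $c_0$ must contain a linear one (see \cite{Kal08}).

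Non-separable spaces which are Lipschitz isomorphic but not isomorphic were found in \cite{AL}. Separable ones appeared only recently \cite{OAI}; see also \cite{Tan}. As far as we recall, two devices used below come from the construction in \cite{OAI}: storing coordinates in positions which depend on the point, and the lifting formula \eqref{lift}. We also recall a companion announcement from the same source, of a space without $c_0$ which is Lipschitz isomorphic to its sum with $c_0$. We have not been able to verify it, and we claim no priority for the consequences which concern only $c_0$ or weak sequential completeness. To our knowledge, the question about the Schur property has remained open, even for embeddings.

Our starting point is a theorem of Kazaniecki, Tselishchev and Wojciechowski \cite{KTW}: along a weakly null sequence in $\mathrm{BV}$ the jump parts of the gradients tend to $0$ in norm. The reason is that jump parts live on thin sets. Two gliding hump arguments with inductively chosen signs show that these sets stabilize and that no mass concentrates in their shrinking neighbourhoods. What is left is a problem at one fixed scale, where compactness is available. We apply this scheme to Lipschitz functions which are locally finite-dimensional away from a small ball. In \cite{KTW} the functionals produced by a gliding hump are automatically continuous. Here we have to add them to the norm, and the main point is that they have the same structure as the functions we started with, so the procedure can be repeated.

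\subsection{Basic definitions and formulation of the main results}

All spaces are real, and $B(x,r)$ is an open ball. Two Banach spaces are Lipschitz isomorphic if there is a bijection between them which is Lipschitz together with its inverse. An unconditional basis satisfies an \emph{upper $p$-estimate} if there is a constant $C$ such that
\begin{equation}\label{upper}
\Big\|\sum_k x_k\Big\|\le C\Big(\sum_k\|x_k\|^p\Big)^{1/p}
\end{equation}
for all finite families of disjointly supported vectors. This holds for the usual basis of $c_0$ and for every unconditional basis in a space of type $p$.

\begin{theorem}\label{main}
Let $X$ have an unconditional basis which satisfies an upper $p$-estimate for some $p>1$. Then there is a separable Banach space $Z$ with the Schur property which is Lipschitz isomorphic to $X\oplus Z$.
\end{theorem}

The space $Z$ is provided by a factorization theorem. We call a linear space $V$ of functions on a metric space \emph{tame} if there is $c>0$ such that for every $x$ the restrictions of the elements of $V$ to $B(x,c)$ form a finite-dimensional space. If $V$ and $V'$ are tame, then so are $V+V'$ and the linear span $V\cdot V'$ of the products.

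A family $\FF$ of $1$-Lipschitz functions on a Banach space is called \emph{thin} if there are tame spaces $V(r)$, $r>0$, and points $z_f$, $f\in\FF$, with the following property: for every $r$ and $f$ there is a $1$-Lipschitz function in $V(r)$ which coincides with $f$ on $\{x:\|x-z_f\|>r\}$.

\begin{theorem}\label{fact}
Let $\FF$ be a thin family on a separable Banach space $M\neq\{0\}$. Then there are a Banach space $Z$ with the Schur property and a Lipschitz map $K:M\to Z$ such that $K(M)$ spans a dense subspace of $Z$ and
\begin{equation}\label{dom}
\Big|\sum_l c_l\big(f(x_l)-f(0)\big)\Big|\le\Big\|\sum_l c_lK(x_l)\Big\|
\end{equation}
for all $f\in\FF$ and all finite families $c_l\in\R$, $x_l\in M$.
\end{theorem}

\textbf{Remark 1.} Take $X=c_0\oplus\ell^2$ in Theorem~\ref{main}. Like every Schur space, $Z$ has the Dunford--Pettis property, is weakly sequentially complete and has no infinite-dimensional reflexive subspace. The space $c_0\oplus\ell^2\oplus Z$ has none of these properties. Hence none of them is a Lipschitz invariant of separable spaces.

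\textbf{Remark 2.} By Aharoni's theorem \cite{Aha} every separable metric space admits a bi-Lipschitz embedding into $c_0$, and therefore into the Schur space $Z$ of Remark~1. By \cite{GK} no Schur space is universal for isometric embeddings.

\textbf{Remark 3.} The upper estimate is used only in Lemma~\ref{change}. We do not know whether Theorem~\ref{main} holds for every separable $X$, for example for $L^1$ or $C[0,1]$.

\section{Scheme of proof and some preliminary reductions}

Besides Theorem~\ref{fact} we need the following geometric statement. It says that a projection with kernel $X$ can be turned into a bijection by a perturbation with thin coordinates.

\begin{proposition}\label{geom}
Let $X$ be as in Theorem~\ref{main}. There are a separable Banach space $U$ and a Lipschitz map $q:X\oplus U\to U$ with $q(0)=0$ such that
\begin{itemize}
\item[(a)] $h(v,u)=u+q(v,u)$ is a Lipschitz isomorphism of $X\oplus U$ onto $U$;
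\item[(b)] for some thin family $\FF$ of functions vanishing at $0$ and all finite sums,
\[
\Big\|\sum_l c_lq(x_l)\Big\|\le 11\sup_{f\in\FF}\Big|\sum_l c_lf(x_l)\Big|.
\]
\end{itemize}
\end{proposition}

Let us deduce Theorem~\ref{main}. Apply Theorem~\ref{fact} to $M=X\oplus U$ and the family from (b). The space $Z$ is separable. By (b) and \eqref{dom} there is a bounded linear operator $Q:Z\to U$ with $QK=q$. Define a Lipschitz map $T:X\oplus Z\to Z$ by
\begin{equation}\label{lift}
T(v,s)=s+K(v,Qs).
\end{equation}
Then $QT(v,s)=h(v,Qs)$. So the equation $T(v,s)=s'$ implies
\[
(v,u)=h^{-1}(Qs'),\qquad s=s'-K(v,u),
\]
where $u=Qs$. Conversely, if $v,u,s$ are defined by these two formulas, then $Qs=h(v,u)-q(v,u)=u$, and hence $T(v,s)=s'$. Thus $T$ is a bijection with a Lipschitz inverse.

Theorem~\ref{fact} is proved in Sections 3 and 4, and Proposition~\ref{geom} in Section 5. We will use the following standard fact.
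\begin{itemize}
\item[$(*)$] If a sequence in an $\ell^1$-sum of Banach spaces is weakly null and each of its coordinates tends to $0$ in norm, then the sequence tends to $0$ in norm.
\end{itemize}
Indeed, otherwise it has a subsequence which is a small perturbation of a seminormalized sequence of disjoint blocks and hence is equivalent to the basis of $\ell^1$. In particular, $\ell^1$-sums of Schur spaces are Schur spaces.

First we reduce Theorem~\ref{fact} to balls by an annular decomposition as in \cite{Kal04}. Suppose that for each $k\ge0$ we have a Schur space $Z_k$ and a $2$-Lipschitz map $K_k:\{\|x\|\le2^{k+1}\}\to Z_k$ with $K_k(0)=0$ which satisfies \eqref{dom} on this ball. Let $\lambda_k$ be the continuous function on $[0,\infty)$ which is constant on $[0,1]$, affine on each $[2^l,2^{l+1}]$, and satisfies $\lambda_k(2^l)=\delta_{kl}$, $l\ge0$. Then $\sum_k\lambda_k=1$ and $\sum_k|\lambda_k'(t)|\le4/t$ a.e. Put
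\[
K(x)=\big(\lambda_k(\|x\|)K_k(x)\big)_{k\ge0}\in\Big(\bigoplus_k Z_k\Big)_{\ell^1},
\]
where an entry is $0$ if its scalar factor is $0$. For $0<\|y\|\le\|x\|$ we have
\[
\|K(x)-K(y)\|\le2\|x-y\|+\frac{4\|x-y\|}{\|y\|}\cdot2\|y\|=10\|x-y\|,
\]
and $\|K(x)\|\le2\|x\|$. Summing over $k$ the inequalities \eqref{dom} for $K_k$ with coefficients $c_l\lambda_k(\|x_l\|)$, we get \eqref{dom} for $K$. It remains to take for $Z$ the closed span of $K(M)$.

Both parts of the proof use the following cut-off functions, a variant of the covers which appear in proofs of Aharoni's theorem. Given a dense sequence $(a_j)_{j\ge1}$ in a metric space, we write $D_N(x)=\min_{j\le N}\operatorname{dist}(x,a_j)$ and $D_0=\infty$. Thus $D_N(x)$ decreases to $0$ for every $x$.

\begin{lemma}\label{cut}
On a separable metric space, for every $t>0$ there are $1/t$-Lipschitz functions $\psi_{t,j}$, $j\ge1$, with values in $[0,1]$ such that $\diam\{\psi_{t,j}\ne0\}\le12t$, and on every ball $B(x,t)$ one of them is identically $1$ and all but finitely many are identically $0$. In particular, their span is tame.
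\end{lemma}

\begin{proof}
Put
\[
\psi_{t,j}(y)=\min\big\{1,\ (6-\operatorname{dist}(y,a_j)/t)_+,\ (D_{j-1}(y)/t-2)_+\big\}.
\]
If $j$ is the first index with $\operatorname{dist}(x,a_j)<4t$, then $\psi_{t,j}=1$ on $B(x,t)$. If $D_N(x)<t$, then $\psi_{t,j}=0$ on $B(x,t)$ for all $j>N$.
\end{proof}

\section{Stabilization near finite sets}

In this section and the next one, $B$ is the closed ball of $M$ with centre $0$ and radius $R\ge1$, and all functions are defined on $B$. We denote by $\mathcal M$ the space of finitely supported signed measures $\mu$ on $B$ with $\mu(B)=0$. We write $\mu(f)=\int f\,d\mu$, and $\|\mu\|_1$ is the total variation.

The next lemma settles the problem at one fixed scale. It plays the role of \cite[Lemma 1]{KTW}; compare also the compact reduction in \cite{ANPP}.

\begin{lemma}\label{stab}
For every tame space $V$ there is a tame space $V^\sharp$ with the following property. If $\mu_n\in\mathcal M$ and $\mu_n(f)\to0$ for every Lipschitz $f\in V^\sharp$, then
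\begin{equation}\label{heads}
\sup\{|\mu_n(g)|: g\in V,\ \Lip g\le1\}\to0.
\end{equation}
\end{lemma}

\begin{proof}
We may assume that $V$ contains the constants. Then it is enough to consider $g$ in the set $\mathcal G=\{g\in V:\Lip g\le1,\ g(0)=0\}$, whose elements are bounded by $R$. Let $c$ be the radius from the definition of tameness. Put
\[
\chi_N=\min\{1,(2-2D_N/c)_+\},\qquad \eta_N=\min\{1,(2-8D_N/c)_+\}.
\]
Let $V^\sharp$ be the span of the functions $\chi_Ng$ with $N\ge1$, $g\in\mathcal G$, and of all sums
\begin{equation}\label{sums}
\sum_{k=1}^\infty(1-\chi_{N_k})\,\eta_{N_{k+1}}\,g_k,\qquad 1\le N_1<N_2<\dots,\quad g_k\in\mathcal G.
\end{equation}
The $k$-th term is $(1+10R/c)$-Lipschitz and vanishes outside the set where $D_{N_k}>c/2$ and $D_{N_{k+1}}<c/4$. These sets are disjoint, so the sum is a Lipschitz function.

To see that $V^\sharp$ is tame, fix $x$ and choose $N$ with $D_N(x)<c/16$. On $B(x,c/16)$ we have $\chi_l=\eta_l=1$ for all $l\ge N$. Hence on this ball $V^\sharp$ is contained in the sum of the spaces $\chi_aV$ and $(1-\chi_a)\eta_bV$ with $a,b\le N$, which is finite-dimensional there.

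For fixed $N$ the function $\chi_N$ vanishes outside finitely many balls of radius $c$. So $\chi_N\mathcal G$ is a bounded subset of a finite-dimensional space of Lipschitz functions from $V^\sharp$, and therefore
\begin{equation}\label{finite}
\lim_{n\to\infty}\sup_{g\in\mathcal G}|\mu_n(\chi_Ng)|=0.
\end{equation}

Suppose that the supremum in \eqref{heads} exceeds $2\delta>0$ for infinitely many $n$. Put $N_1=1$ and $n_0=0$. Given $N_k$, use \eqref{finite} to find $n_k>n_{k-1}$ and $g_k\in\mathcal G$ with $|\mu_{n_k}((1-\chi_{N_k})g_k)|>\delta$. Then take $N_{k+1}>N_k$ such that $D_{N_{k+1}}\le c/8$ on $\supp\mu_{n_k}$. Denote the $k$-th term of \eqref{sums} by $u_k$. We have $|\mu_{n_k}(u_k)|>\delta$, and all later terms will vanish on $\supp\mu_{n_k}$. Replacing $g_k$ by $-g_k$ if necessary, we get $|\mu_{n_k}(u_1+\dots+u_k)|>\delta$. The resulting sum $f\in V^\sharp$ satisfies $|\mu_{n_k}(f)|>\delta$ for all $k$, which is a contradiction.
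\end{proof}

\section{Reasoning for a single ball}

\subsection{Preparation}

Put $\lip g(x)=\limsup_{y\to x}|g(y)-g(x)|/\|y-x\|$. Since $B$ is convex, $\Lip g=\sup_x\lip g(x)$ for every Lipschitz function $g$. Every point of $B$ is an endpoint of a segment of length $1$ contained in $B$. Hence
\begin{equation}\label{small}
\diam\{g\ne0\}\le r<1\quad\Longrightarrow\quad \|g\|_\infty\le r\Lip g.
\end{equation}

The humps which we are going to add will have nested supports, so their Lipschitz constants could accumulate. To prevent this, we flatten a function before putting a new hump on it.

\begin{lemma}\label{flat}
For $r,\eps>0$ there are $r'\in(0,r/2]$ and a tame space $\Psi$ with the following property. If $a\in A\subset B$ and $\diam A\le r'$, then there is a Lipschitz function $\varphi\in\Psi$ such that $0\le\varphi\le1$, $\varphi=1$ on $\overline A$, $\diam\{\varphi\ne0\}\le r$, and for every Lipschitz $g$ the function $\widetilde g=g-\varphi\cdot(g-g(a))$ satisfies
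\begin{equation}\label{flatest}
\lip\widetilde g\le(1-\varphi)\lip g+\eps\Lip g.
\end{equation}
\end{lemma}

\begin{proof}
Take an integer $k\ge12/\eps$. Put $t_l=2r\cdot24^{-l}$ for $1\le l\le k$, and $r'=t_k/2$. Let $\Psi$ be the span of the functions $\psi_{t_l,j}$ from Lemma~\ref{cut}. For each $l$ choose among them a function $\psi_l$ of scale $t_l$ which equals $1$ on $B(a,t_l)$, and put $\varphi=\frac1k\sum_l\psi_l$. Then $\varphi=1$ on $\overline A$, and the set $\{\varphi\ne0\}=\{\psi_1\ne0\}$ has diameter at most $12t_1=r$.

We have $\lip\psi_l(x)=0$ unless $t_l\le\|x-a\|\le12t_l$, and these annuli are disjoint. Therefore $\|x-a\|\lip\varphi(x)\le12/k\le\eps$. Now \eqref{flatest} follows from the product rule applied to $\widetilde g=g(a)+(1-\varphi)(g-g(a))$.
\end{proof}

Put $r_1=1/2$. For $i\ge1$ let $r_{i+1}$ and $\Psi_i$ be given by Lemma~\ref{flat} with $r=r_i$ and $\eps=2^{-i}$. These objects are fixed from now on.

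Let $\VV=(V_i)_{i\ge0}$ be a sequence of tame spaces. We denote by $\FF(\VV)$ the set of limits of all sequences $(f_i)_{i\ge0}$ such that
\begin{equation}\label{class}
f_i\in V_i,\qquad \Lip f_i\le1,\qquad \diam\{f_{i+1}\ne f_i\}\le r_{i+1}\qquad(i\ge0).
\end{equation}
By \eqref{small} such sequences converge uniformly. We define a seminorm on $\mathcal M$ by
\[
\|\mu\|_\VV=\sup_{f\in\FF(\VV)}|\mu(f)|.
\]
The following lemma excludes concentration at small scales. It is the counterpart of \cite[Lemma 2]{KTW}.

\begin{lemma}\label{conc}
For every $\VV$ there is a sequence $\VV'$ of tame spaces with the following property. Suppose that $\mu_n\in\mathcal M$, that $\mu_n(f)\to0$ for every $f\in\FF(\VV')$, and that \eqref{heads} holds for each $V=V_i$. Then $\|\mu_n\|_\VV\to0$.
\end{lemma}

We prove this lemma at the end of the section.

\subsection{The end of proof of Theorem~\ref{fact}}

Let $\FF$ be a thin family. Let $\VV^0$ be the sequence whose $i$-th term is the restriction of $V(r_{i+1}/2)$ to $B$. By the definition of thinness, the restriction of every $f\in\FF$ belongs to $\FF(\VV^0)$.

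Consider the smallest collection of sequences which contains $\VV^0$ and, together with each $\VV=(V_i)$, contains $\VV'$ and all the constant sequences $(V_i^\sharp,V_i^\sharp,\dots)$, $i\ge0$. It is countable, so we list it as $\VV^0,\VV^1,\dots$. Put
\[
\|\mu\|=\sum_{m=0}^\infty2^{-m}\|\mu\|_{\VV^m},
\]
and let $Z$ be the completion of $\mathcal M$ modulo the kernel of this seminorm. The map $K(x)=\delta_x-\delta_0$ is $2$-Lipschitz from $B$ to $Z$, and the term with $m=0$ gives \eqref{dom}.

It remains to check the Schur property. By density, it is enough to consider a weakly null sequence which consists of elements $\mu_n\in\mathcal M$. Each $f\in\bigcup_m\FF(\VV^m)$ defines a bounded functional on $Z$, so $\mu_n(f)\to0$. Fix $m$ and write $\VV^m=(V_i)$. Every $1$-Lipschitz function from $V_i^\sharp$ belongs to $\FF(V_i^\sharp,V_i^\sharp,\dots)$. Hence Lemma~\ref{stab} gives \eqref{heads} for each $V_i$, and then Lemma~\ref{conc} gives $\|\mu_n\|_{\VV^m}\to0$. The space $Z$ embeds isometrically into the $\ell^1$-sum of the completions with respect to $2^{-m}\|\cdot\|_{\VV^m}$. So $(*)$ yields $\|\mu_n\|\to0$. By the reduction in Section 2, Theorem~\ref{fact} follows.

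\subsection{Proof of Lemma~\ref{conc}}

Define an increasing sequence of tame spaces by
\[
Y_1=\R\cdot1+V_0+V_1,\qquad Y_i=Y_{i-1}+\Psi_{i-1}\cdot Y_{i-1}+V_i\quad(i\ge2),
\]
and put $\VV'=(Y_{i+1})_{i\ge0}$. Let $\Pi_i=\prod_{l=1}^{i-1}(1+2^{-l})$, so that $1\le\Pi_i<3$.

Suppose that $\|\mu_n\|_\VV>3\delta>0$ for infinitely many $n$. We will construct functions $H_1=0,H_2,\dots$ such that for $i\ge2$
\begin{equation}\label{H}
H_i\in Y_i,\qquad \Lip H_i\le2\Pi_i,\qquad \diam\{H_i\ne H_{i-1}\}\le r_{i-1},
\end{equation}
together with indices $n_1<n_2<\dots$ and $1=b_0<b_1<\dots$ such that
\begin{equation}\label{big}
|\mu_{n_k}(H_{b_k})|>2\delta.
\end{equation}

\subsubsection{Choice of a hump}
Assume that $n_l$ for $l<k$ and $H_i$ for $i\le b_{k-1}$ are defined. Take $a=a_k\ge b_{k-1}$ so large that
\begin{equation}\label{gap}
24\,r_{a_k}\|\mu_{n_l}\|_1<\delta\qquad\text{for all }l<k,
\end{equation}
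and put $H_i=H_{b_{k-1}}$ for $b_{k-1}<i\le a$. Choose $n_k$, larger than the previous indices, such that $\|\mu_{n_k}\|_\VV>3\delta$ and the supremum in \eqref{heads} for $V=V_a$ is less than $\delta$. Then there are a sequence $(f_i)$ as in \eqref{class} and an index $b=b_k>a$ with $|\mu_{n_k}(f_b)|>3\delta$. Consequently,
\begin{equation}\label{hump}
|\mu_{n_k}(f_b-f_a)|>2\delta.
\end{equation}
For $a<i\le b$ let $A_i$ be a nonempty set of diameter at most $r_i$ outside which $f_i=f_{i-1}$. Put $\Omega_a=\emptyset$ and $\Omega_i=\Omega_{i-1}\cup\overline{A_i}$.

\subsubsection{Adding the hump}
Put $G_a=H_a$. For $a<i\le b$ let $G_i=\widetilde{G}_{i-1}$ be given by Lemma~\ref{flat} for the set $A_i$, with a function $\varphi_i\in\Psi_{i-1}$. Then $G_i\in Y_i$. We claim that
\begin{equation}\label{G}
\lip G_i\le2\Pi_a\mathbf 1_{B\setminus\Omega_i}+2(\Pi_i-\Pi_a),\qquad a\le i\le b.
\end{equation}
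This is true for $i=a$. If it is true for $i-1$, then $\Lip G_{i-1}\le2\Pi_{i-1}$. Since $\varphi_i=1$ on $\overline{A_i}$, the estimate \eqref{flatest} gives
\[
\lip G_i\le2\Pi_a\mathbf 1_{B\setminus\Omega_i}+2(\Pi_{i-1}-\Pi_a)+2^{-(i-1)}\cdot2\Pi_{i-1},
\]
which is \eqref{G}.

By \eqref{hump} there is a sign $\epsilon_k$ with $|\mu_{n_k}(G_b+\epsilon_k(f_b-f_a))|>2\delta$. Put
\[
H_i=G_i+\epsilon_k(f_i-f_a),\qquad a<i\le b.
\]
Then \eqref{big} holds and $H_i\in Y_i$. Since $\lip(f_i-f_a)\le2\cdot\mathbf 1_{\Omega_i}$, the bound \eqref{G} gives $\Lip H_i\le2\Pi_i$. Finally, $H_i=H_{i-1}$ outside the set $\{\varphi_i\ne0\}$, whose diameter is at most $r_{i-1}$. This proves \eqref{H}.

\subsubsection{Passing to the limit}
By \eqref{H} the functions $H_{i+1}/6$ satisfy \eqref{class} for $\VV'$. So $H=\lim H_i$ exists and $H/6\in\FF(\VV')$. By \eqref{small},
\[
\|H-H_{b_k}\|_\infty\le\sum_{i>a_{k+1}}12\,r_{i-1}\le24\,r_{a_{k+1}}.
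\]
Together with \eqref{big} and \eqref{gap} this gives $|\mu_{n_k}(H)|>\delta$ for every $k$, contrary to the assumption. The lemma is proved.

\section{Passing from the factorization to a Lipschitz isomorphism}

In this section we prove Proposition~\ref{geom}. We first describe many Lipschitz isomorphisms of $X\oplus U$ onto $U$. Then we let the choice among them vary slowly with the point, in the spirit of Ribe's construction \cite{Ribe}.

\subsection{The space $U$}

After a renorming, the basis of $X$ is normalized and $1$-unconditional. Let $E=c_0(X)$. Its natural basis, listed in any order as $(e_n)_{n\ge1}$, is $1$-unconditional and satisfies \eqref{upper}. The shift
\[
\sigma:X\oplus_\infty E\to E,\qquad \sigma(v,(w^1,w^2,\dots))=(v,w^1,w^2,\dots),
\]
is a surjective isometry which maps basis vectors to basis vectors. Absolute values of vectors and inequalities between vectors are understood coordinatewise.

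Let $\Gamma$ be Rado's graph \cite{Rado}. It is a countable graph which contains every countable graph as an induced subgraph. A clique is a set of pairwise adjacent vertices. For a finitely supported array $u=(u_{n,j})_{n\ge1,\,j\in\Gamma}$ and a nonempty set $S\subset\Gamma$ put
\[
[u]_S=\sum_n\Big(\sup_{j\in S}|u_{n,j}|\Big)e_n,\qquad
\|u\|=\sup\{\|[u]_S\|_E: S\text{ is a clique}\}.
\]
Let $U$ be the completion. The unit arrays form a $1$-unconditional basis of $U$, and these formulas remain valid on $U$ whenever $S$ is contained in a finite union of cliques. If $k$ cliques suffice, then $\|[u]_S\|\le k\|u\|$. We write $u_n$ for the row $(u_{n,j})_j$.

Put $M=X\oplus_\infty U$. On each of $X$, $E$, $U$ and $M$ we denote by $P_n$ the projection which deletes the coordinates, or rows, with index less than $n$. Since $\sigma$ is a bijection between the bases, there is a nondecreasing sequence $m(n)\le n$ with $m(n)\to\infty$ such that $P_n\sigma(v,w)=P_n\sigma(P_{m(n)}v,P_{m(n)}w)$. Define
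\[
\rho_n(x)=\|P_{m(n)}x\|+2^{-n},\qquad x\in M.
\]
These functions are positive and $1$-Lipschitz, and they decrease to $0$ pointwise.

\subsection{Frames}

A \emph{profile} is a finitely supported function $\gamma:\Gamma\to[0,1]$ with maximum $1$. We need a nonlinear substitute for a functional which takes the value $1$ on $\gamma$.

\begin{lemma}\label{kappa}
There are numbers $\kappa(\gamma,a)$, defined for all profiles $\gamma$ and all $a:\Gamma\to\R$, such that $\kappa(\gamma,0)=0$ and
\begin{align}
\kappa(\gamma,a+t\gamma)&=\kappa(\gamma,a)+t\qquad(t\in\R),\label{k1}\\
|\kappa(\gamma,a)-\kappa(\gamma,a')|&\le2\max_{\supp\gamma}|a-a'|,\label{k2}\\
|\kappa(\gamma,a)-\kappa(\gamma',a)|&\le16\|\gamma-\gamma'\|_\infty\max_{\supp\gamma\cup\supp\gamma'}|a|.\label{k3}
\end{align}
\end{lemma}

\begin{proof}
For $0<s\le1$ put
\[
g_\gamma(s)=\max\Big\{\frac{a_j}{\max(\gamma_j,1/2)}:\gamma_j\ge s\Big\},\qquad
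\kappa(\gamma,a)=2\int_{1/2}^1g_\gamma(s)\,ds.
\]
Only \eqref{k3} needs an argument. Let $\delta=\|\gamma-\gamma'\|_\infty$ and let $A$ be the maximum in \eqref{k3}. Since $|g_\gamma|,|g_{\gamma'}|\le2A$, we may assume that $\delta\le1/4$. Then $g_\gamma(s)\le g_{\gamma'}(s-\delta)+4A\delta$ for $s\in[1/2,1]$. Integrating, we get $\kappa(\gamma,a)\le\kappa(\gamma',a)+12A\delta$, and we finish by symmetry.
\end{proof}

A \emph{frame} is a sequence $\gamma=(\gamma_n)_{n\ge1}$ of profiles such that $S(\gamma)=\bigcup_n\supp\gamma_n$ is contained in a union of two cliques. For a frame $\gamma$ define $I^\gamma:E\to U$ and $W^\gamma:U\to E$ by
\[
(I^\gamma w)_{n,j}=\gamma_{n,j}w_n,\qquad (W^\gamma u)_n=\kappa(\gamma_n,u_n).
\]
The map $I^\gamma$ is a linear contraction. By \eqref{k1} and \eqref{k2},
\begin{equation}\label{W}
W^\gamma(u+I^\gamma w)=W^\gamma u+w,\qquad |W^\gamma u-W^\gamma u'|\le2[u-u']_{S(\gamma)}.
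\end{equation}
In particular, $W^\gamma$ does take values in $E$ and is $4$-Lipschitz. For $x=(v,u)\in M$ put
\[
d^\gamma(x)=\sigma(v,W^\gamma u)-W^\gamma u,\qquad L^\gamma x=u+I^\gamma d^\gamma(x).
\]
By \eqref{W} we have $W^\gamma L^\gamma x=\sigma(v,W^\gamma u)$. It follows that $L^\gamma:M\to U$ is a bijection with inverse
\begin{equation}\label{inv}
u'\mapsto\big(v,\ u'+I^\gamma(w-W^\gamma u')\big),\qquad\text{where }(v,w)=\sigma^{-1}(W^\gamma u').
\end{equation}
Both $L^\gamma$ and its inverse are $9$-Lipschitz.

Next we estimate the effect of a change of the frame. For $\eps>0$ and $\rho>0$ put
\[
\beta(\rho)=\eps\log\log(e+1/\rho),\qquad
\omega(\rho)=\frac1{(1+e\rho)\log(e+1/\rho)},\qquad
\Lambda(\rho)=\frac{\eps\,\omega(\rho)}\rho.
\]
Then $\Lambda=-\beta'$, and both $\beta$ and $\Lambda$ are decreasing bijections of $(0,\infty)$. Since $p>1$, we have $\sum_{k\in\mathbb Z}\omega(2^k)^p<\infty$.

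\begin{lemma}\label{change}
There is a constant $C_0$, independent of $\eps$, with the following property. Let $x\in M$, $\tau,\eta\ge0$, and let $\gamma,\gamma'$ be frames such that
\[
\|\gamma_n-\gamma_n'\|_\infty\le\tau\Lambda(\rho_n(x)/2)\qquad\text{whenever }\rho_n(x)>\eta.
\]
Then $\|L^\gamma x-L^{\gamma'}x\|\le C_0(\eps\tau+\eta)$.
\end{lemma}

\begin{proof}
Let $x=(v,u)$ and $\delta_n=\|\gamma_n-\gamma_n'\|_\infty\le1$. Put $b=|d^\gamma(x)|+32[u]_{S(\gamma)\cup S(\gamma')}$. By \eqref{W} and the choice of $m(n)$ we have $\|P_nd^\gamma(x)\|\le8\rho_n(x)$, and hence
\begin{equation}\label{tail}
\|P_nb\|\le136\rho_n(x).
\end{equation}
By \eqref{k3},
\[
\|L^\gamma x-L^{\gamma'}x\|\le\|(I^\gamma-I^{\gamma'})d^\gamma(x)\|+2\|W^\gamma u-W^{\gamma'}u\|\le2\Big\|\sum_n\delta_nb_ne_n\Big\|.
\]
By \eqref{tail}, the part of the last sum over the indices with $\rho_n(x)\le\eta$ has norm at most $136\eta$. Split the other indices into the groups $2^k<\rho_n(x)\le2^{k+1}$, $k\in\mathbb Z$. Applying \eqref{tail} to the first index of a group, we see that the sum over the $k$-th group has norm at most
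\[
\tau\Lambda(2^{k-1})\cdot136\cdot2^{k+1}=544\,\eps\tau\,\omega(2^{k-1}).
\]
The groups are disjoint, so it remains to apply \eqref{upper}.
\end{proof}

From now on $\eps=1/(100C_0)$.

\subsection{Frames which depend on the point}

For $i\ge3$ put $s_i=\beta^{-1}(i-2)$ and $t_i=1/\Lambda(s_i)$. Both sequences decrease to $0$. The \emph{cells of level $i\ge3$} are the nonzero functions given by Lemma~\ref{cut} for the space $M$ and $t=t_i$. At each of the levels $0,1,2$ there is a single cell, the constant function $1$. Cells with different indices are regarded as different.

Join two cells by an edge if there is a point at which both are nonzero. We identify this countable graph with an induced subgraph $J$ of $\Gamma$, and we write $\psi_j$ and $i(j)$ for the cell $j\in J$ and its level. The universality of $\Gamma$ is needed because the cells can be chosen only after the norm of $U$ is fixed.

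Put $\theta_i(\rho)=\min\{1,(2-|\beta(\rho)-i|)_+\}$ and
\[
\gamma_{n,j}(x)=\min\big\{\psi_j(x),\ \theta_{i(j)}(\rho_n(x))\big\}\quad(j\in J),\qquad \gamma_{n,j}(x)=0\quad(j\notin J).
\]
For fixed $n$ and $x$, at most four of the numbers $\theta_i(\rho_n(x))$ are nonzero and one of them equals $1$. So $\gamma_n(x)$ is a profile by Lemma~\ref{cut}. The cells which do not vanish at $x$ form a clique. Hence $\gamma(x)=(\gamma_n(x))_n$ is a frame and $S(\gamma(x))$ is a clique. Moreover,
\begin{equation}\label{slow}
\|\gamma_n(x)-\gamma_n(y)\|_\infty\le\Lambda(\rho)\|x-y\|,\qquad\rho=\min\{\rho_n(x),\rho_n(y)\}.
\end{equation}
Indeed, this bound holds for $\theta_i\circ\rho_n$ because $\Lambda=-\beta'$ decreases, and this settles the levels $i\le2$. Let $i\ge3$. If $\rho>s_i$, the entries of level $i$ vanish at both points. If $\rho\le s_i$, the cells of level $i$ have Lipschitz constant at most $1/t_i\le\Lambda(\rho)$.

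We define
\[
h(x)=L^{\gamma(x)}x,\qquad q(x)=I^{\gamma(x)}d^{\gamma(x)}(x).
\]
Thus $h(v,u)=u+q(v,u)$ and $q(0)=0$.

\subsection{The end of proof of Proposition~\ref{geom}}

\subsubsection{The map $h$ is bi-Lipschitz}
Fix $x,y\in M$. Put $\gamma_n=\gamma_n(x)$ if $\rho_n(x)\ge\rho_n(y)$, and $\gamma_n=\gamma_n(y)$ otherwise. Then $S(\gamma)$ lies in a union of two cliques, so $\gamma$ is a frame. If $\gamma_n\ne\gamma_n(x)$, then the minimum in \eqref{slow} equals $\rho_n(x)$. Hence Lemma~\ref{change} applies at the point $x$ to the frames $\gamma$ and $\gamma(x)$, with $\tau=\|x-y\|$ and $\eta=0$. The same is true for $y$. We get
\[
\|h(x)-L^\gamma x\|\le\frac{\|x-y\|}{100},\qquad\|h(y)-L^\gamma y\|\le\frac{\|x-y\|}{100}.
\]
Since $L^\gamma$ and its inverse are $9$-Lipschitz,
\[
\tfrac1{12}\|x-y\|\le\|h(x)-h(y)\|\le10\|x-y\|.
\]
In particular, $q$ is $11$-Lipschitz.

\subsubsection{The map $h$ is onto}
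We use Ekeland's principle \cite{Eke}: for a continuous function $\Phi\ge0$ on a Banach space and $\lambda>0$ there is a point $x$ with $\Phi(y)\ge\Phi(x)-\lambda\|x-y\|$ for all $y$. Fix $u^0\in U$ and take such a point $x$ for $\Phi(y)=\|h(y)-u^0\|$ and $\lambda=1/18$. Suppose that $z=u^0-h(x)\ne0$. Put $\gamma=\gamma(x)$ and
\[
y_t=(L^\gamma)^{-1}(h(x)+tz),\qquad0<t\le1.
\]
Then $\|y_t-x\|\le9t\|z\|$, and therefore
\begin{equation}\label{eke}
\Phi(y_t)\ge(1-t/2)\|z\|.
\end{equation}

Put $g=2[z]_{S(\gamma)}$ and $(g',g'')=\sigma^{-1}g$. By \eqref{W} and \eqref{inv},
\[
|y_t-x|\le t\xi,\qquad\text{where }\xi=\big(g',\ |z|+I^\gamma(g''+g)\big)\in M.
\]
Choose $N$ with $\|P_{m(N)}\xi\|\le\eps\|z\|$, and then $t$ with $t\|\xi\|\le2^{-N}$. For $n<N$ we have $\rho_n(y_t)\le\rho_n(x)+2^{-N}\le2\rho_n(x)$. For $n\ge N$ we have $\rho_n(y_t)\le\rho_n(x)+\eps t\|z\|$. In both cases
\[
\rho_n(x)\ge\rho_n(y_t)/2\qquad\text{whenever }\rho_n(y_t)>2\eps t\|z\|.
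\]
By \eqref{slow}, Lemma~\ref{change} applies at the point $y_t$ to the frames $\gamma$ and $\gamma(y_t)$, with $\tau=9t\|z\|$ and $\eta=2\eps t\|z\|$. It gives $\|h(y_t)-h(x)-tz\|\le\frac{11}{100}t\|z\|$. Hence $\Phi(y_t)\le(1-\frac{89}{100}t)\|z\|$, which contradicts \eqref{eke}. So $h(x)=u^0$, and (a) is proved.

\subsubsection{The coordinates of $q$ form a thin family}
Let $q_{n,j}$ be the coordinates of $q$. They vanish for $j\notin J$. Let $\FF$ consist of all finite sums
\begin{equation}\label{family}
f=\frac1{11}\sum_n\alpha_n\,q_{n,j(n)},
\end{equation}
where $\|\sum_n\alpha_ne_n^*\|_{E^*}\le1$ and all $j(n)$ belong to one clique contained in $J$. These functions are $1$-Lipschitz and vanish at $0$. The inequality in (b) follows from the definition of the norm of $U$. It remains to show that $\FF$ is thin.

Given $r>0$, choose $i\ge3$ with $24t_{i+1}\le r$. If $i(j)\le i$ and $q_{n,j}(y)\ne0$, then $\psi_j(y)\ne0$ and $\beta(\rho_n(y))<i+2$, that is, $\rho_n(y)>s_{i+4}$. Put $c=\min\{t_i,s_{i+4}/2\}$ and let $y$ range over a ball $B(x,c)$. By Lemma~\ref{cut}, the first condition leaves only finitely many $j$. The second one forces $\rho_n(x)>s_{i+4}/2$ and so leaves only finitely many $n$. Thus all the sums $\sum_n\sum_{i(j)\le i}c_{n,j}q_{n,j}$ with real coefficients are well defined, and they form a tame space $V(r)$.

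For $f$ as in \eqref{family}, let $j^*$ be a cell of the highest level among the $j(n)$, and let $z_f$ be a point with $\psi_{j^*}(z_f)\ne0$. Delete from \eqref{family} the terms with $i(j(n))>i$. The resulting function belongs to $V(r)$. It also belongs to $\FF$ by unconditionality, so it is $1$-Lipschitz. If the $n$-th term was deleted, then the sets $\{\psi_{j(n)}\ne0\}$ and $\{\psi_{j^*}\ne0\}$ intersect, and both have diameter at most $12t_{i+1}$. Hence this term vanishes wherever $\|x-z_f\|>r$. This proves that $\FF$ is thin and completes the proofs of Proposition~\ref{geom} and Theorem~\ref{main}.

\end{document}
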